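\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=31mm]{geometry}
\usepackage{mathtools,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cK}{\mathrm{cK}}
\newcommand{\pin}{\mathrm{pin}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\overline\partial}

\title[A Converse to Wu's Theorem]{Complete K\"ahler Metrics of Negative Sectional Curvature: A Converse to Wu's Theorem}
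\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which simply connected complex manifolds carry a complete K\"ahler metric of nonpositive sectional curvature. They are exactly those that have a strictly plurisubharmonic Morse exhaustion with a single critical point, and each of them also carries a complete K\"ahler metric of strictly negative sectional curvature. This is a converse to Wu's theorem that K\"ahler Cartan--Hadamard manifolds are Stein. It follows from an extension theorem for negatively curved K\"ahler metrics, which also gives pinched metrics on strongly pseudoconvex domains and negatively curved metrics on total spaces of vector bundles. The analogous converse for curvature at most $-1$ is shown to fail.
\end{abstract}

\maketitle
\pagestyle{plain}

\section{Introduction}

\subsection{Background and main results}
Let $X$ be a simply connected complex manifold of dimension $n$. If $X$ has a complete K\"ahler metric with Riemannian sectional curvature $K\le0$, then $X$ is diffeomorphic to $\R^{2n}$, but many complex structures are possible. This paper answers the following uniformization question.

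\begin{center}
Question: Which complex manifolds are K\"ahler Cartan--Hadamard manifolds?
\end{center}

\textbf{Notation.} A complex manifold has $\cK_{\le0}$ if it carries a complete K\"ahler metric with $K\le0$. We use $\cK_{<0}$ and $\cK_{\le-1}$ in the same way, and $\cK_{\pin}$ when $K$ lies between two negative constants. A smooth function $\rho$ is an \emph{exhaustion} if $\{\rho\le t\}$ is compact for all $t<\sup\rho$ and the supremum is not attained. It is \emph{unicritical} if it is strictly plurisubharmonic and has exactly one critical point, which is nondegenerate.

Necessary conditions have been known for a long time. Wu showed that a K\"ahler Cartan--Hadamard manifold is Stein, because the squared distance from a point is strictly plurisubharmonic; see \cite{GW}. McDuff \cite{McDuff} showed that it is symplectomorphic to $\C^n$. Under stronger negativity it was conjectured to be a bounded domain \cite{Wu,SY,Yau,WY}. Two recent preprints \cite{OA1,OA2} give counterexamples, one of them with pinched curvature.

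Sufficient conditions have come from special potentials. Klembeck \cite{Klembeck} computed the curvature near a strongly pseudoconvex boundary. Bland \cite{Bland} treated Thullen domains, Seshadri \cite{Seshadri} treated $\C^n$, and disc bundles and tubes are treated in \cite{HCWZ,OA1,OA2}. Products admit no complete K\"ahler metric whose curvature is negatively pinched, in several senses \cite{Yang,Seshadri,SZ}, although Broder and Gaussier \cite{BG} found one on the bidisc with holomorphic bisectional curvature at most $-1$. For bisectional curvature, Wang \cite{Wang} characterized the total spaces of vector bundles over compact manifolds that carry a complete negatively curved K\"ahler metric. His construction applies Calabi's ansatz \cite{Calabi} to the fiber norm, and it is our starting point. We apply the ansatz to an arbitrary exhaustion, with no symmetry, and we control all real two-planes.

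Our main result is the following. Figure~\ref{fig} displays it.

\begin{theorem}\label{main1}
Let $X$ be a connected, simply connected complex manifold of positive dimension.
\begin{enumerate}
\item $X$ has $\cK_{\le0}$ if and only if $X$ has $\cK_{<0}$, if and only if $X$ has a unicritical exhaustion. In this case the metric can be chosen with bounded curvature which is very strongly negative in the sense of Siu \cite{Siu}.
\item If $X$ has $\cK_{\le-1}$, then $X$ has a bounded unicritical exhaustion.
\item If $X$ is a relatively compact strongly pseudoconvex domain with a unicritical defining function, smooth up to the boundary, then $X$ has $\cK_{\pin}$.
\end{enumerate}
\end{theorem}

\begin{figure}[htbp]
\[
\begin{array}{ccccc}
\cK_{\le0}\Longleftrightarrow\cK_{<0}&\quad&\cK_{\le-1}&\quad&\cK_{\pin}\\[1mm]
\Updownarrow&&\Downarrow&&\Uparrow\\[1mm]
\text{unicritical}&&\text{bounded unicritical}&&\text{unicritical}\\
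\text{exhaustion}&&\text{exhaustion}&&\text{defining function}
\end{array}
\]
\caption{Curvature and exhaustions on a simply connected complex manifold}
\label{fig}
\end{figure}

The necessity statements in (1) and (2) are classical. The new content is the existence of the metrics. The converse of (2) is false in every dimension $n\ge2$; see Section~\ref{Cex}.

Theorem~\ref{main1} has the following consequences. Parts (2)--(4) also use the work of Cieliebak and Eliashberg \cite{CE}.

\begin{corollary}\label{cor}
\leavevmode
\begin{enumerate}
\item Every convex domain and every balanced pseudoconvex domain in $\C^n$ has $\cK_{<0}$. So does every product of K\"ahler Cartan--Hadamard manifolds. In particular, polydiscs and all bounded symmetric domains have $\cK_{<0}$.
\item A simply connected complex manifold has $\cK_{<0}$ if and only if it is Stein and its Weinstein structure is homotopic to one with a single critical point.
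\item $Y\times\C$ has $\cK_{<0}$ for every contractible Stein manifold $Y$.
\item Let $X$ be simply connected and the interior of a compact Stein domain of complex dimension two. Then $X$ has $\cK_{\le0}$ if and only if $X$ has $\cK_{\pin}$, if and only if $\partial X$ is diffeomorphic to $S^3$.
\end{enumerate}
\end{corollary}

\begin{remark}
By (2), the existence of a negatively curved complete K\"ahler metric on a simply connected Stein manifold is a question of symplectic topology. It is not a question of smooth topology, since there are Stein manifolds diffeomorphic to $\R^{2n}$ that are not symplectomorphic to $\C^n$ \cite{McLean}.
\end{remark}

The method also works when the critical point is replaced by a compact submanifold. Part (1) of the next theorem is the sectional curvature counterpart of \cite[Theorem~1.1(4)]{Wang}. Both parts are K\"ahler versions of Anderson's theorem on vector bundles over negatively curved manifolds \cite{Anderson}.

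\begin{theorem}\label{main2}
\leavevmode
\begin{enumerate}
\item Let $E$ be a holomorphic vector bundle of positive rank over a connected compact complex manifold $M$. Then $\Tot(E)$ carries a complete K\"ahler metric with $K<0$ and totally geodesic zero section if and only if $M$ has $\cK_{<0}$ and $E$ is Griffiths-negative. In this case the unit ball bundle of a Griffiths-negative metric has $\cK_{\pin}$.
\item Every closed Riemannian manifold $Z$ with $K<0$ is a totally geodesic Lagrangian submanifold of a complete K\"ahler manifold which has pinched negative curvature, is Stein, and is diffeomorphic to $TZ$.
\end{enumerate}
\end{theorem}

\subsection{Organization of this paper}
Section 2 fixes conventions and proves the necessary conditions.

Section 3 contains the main step, Theorem~\ref{ext}. A negatively curved K\"ahler metric $\omega_0$ on a compact domain with strictly convex boundary extends to a complete negatively curved metric
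\begin{equation}
\omega=\omega_0+\ddb F(\rho),
\end{equation}
provided that $\rho$ is strictly plurisubharmonic and has no critical points outside the domain.

Section 4 deduces Theorem~\ref{main1} and Corollary~\ref{cor}, and Section 5 proves Theorem~\ref{main2}.

Section 6 disproves the converse of Theorem~\ref{main1}(2).

\section{Elementary Curvature Obstructions}

\subsection{Conventions}
We identify a K\"ahler form $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$ with its Hermitian metric. A real vector with $(1,0)$-part $U$ has squared length $g_{i\bar j}U^i\overline{U^j}$. Put
\begin{equation}\label{curv}
R_{i\bar jk\bar l}=-\partial_i\partial_{\bar j}g_{k\bar l}+g^{r\bar s}\,\partial_ig_{k\bar s}\,\partial_{\bar j}g_{r\bar l},
\qquad
Q_\omega(H)=R_{i\bar jk\bar l}H^{i\bar j}H^{k\bar l},
\end{equation}
where $H$ is a Hermitian tensor. If two real vectors have $(1,0)$-parts $U,V$, then the numerator of their sectional curvature is $\frac12Q_\omega(H)$, where
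\begin{equation}\label{dec}
H=\sqrt{-1}\,(U\otimes\overline V-V\otimes\overline U).
\end{equation}
If the vectors are orthonormal, then $2\le|H|_\omega^2\le4$.

The tensors \eqref{dec} form a closed cone $\mathcal D$, which does not depend on the metric. It consists of the Hermitian tensors with at most one positive and at most one negative eigenvalue. Thus $K<0$ means that $Q_\omega<0$ on $\mathcal D\setminus\{0\}$. The curvature is \emph{very strongly negative} if $Q_\omega(H)<0$ for every Hermitian $H\ne0$.

For a real function $\rho$, let $L=\partial\overline\partial\rho$ be its Levi form and $S=\nabla\partial\rho$ the $(2,0)$-part of its covariant Hessian. On a real vector with $(1,0)$-part $U$,
\begin{equation}\label{hess}
\Hess\rho=2\bigl(L(U,\overline U)+\re S(U,U)\bigr).
\end{equation}
Hence $\Hess\rho$ is positive definite on a complex subspace if and only if $|S(U,U)|<L(U,\overline U)$ for all nonzero $U$ in that subspace.

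\subsection{Necessary conditions}

\begin{theorem}[Related to Theorem~\ref{main1}(1) and (2)]\label{nec}
If a simply connected manifold $X$ has $\cK_{\le0}$, then it has a unicritical exhaustion. If it has $\cK_{\le-1}$, then it has a bounded one.
\end{theorem}

\begin{proof}
Let $r$ be the distance from a point. If $K\le0$, then $r^2$ is a smooth exhaustion with positive definite Hessian. It is unicritical by \eqref{hess}.

If $K\le-1$, then $\Hess r\ge\coth r\,(g-dr^2)$ as real forms. Let $f(r)=\tanh^2(r/2)$. For a unit vector $e$, put $m=dr(e)^2+dr(Je)^2\in[0,1]$. Then
\[
\Hess f(e,e)+\Hess f(Je,Je)\ge mf''+(2-m)f'\coth r .
\]
The right side is affine in $m$. It is positive at $m=0$, and equals $\cosh^{-4}(r/2)$ at $m=1$. Since $f$ is smooth with a nondegenerate minimum at $r=0$, it is a bounded unicritical exhaustion.
\end{proof}

\section{Extension of Negatively Curved Metrics}

Let $(X,\omega_0)$ be a K\"ahler manifold and $\rho$ a smooth function on $X$. We consider two cases.
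\begin{enumerate}[label=(\Alph*)]
\item $\rho$ is an unbounded exhaustion. We put $T=\infty$.
\item $\omega_0$ and $\rho$ are defined on a larger complex manifold, $X=\{\rho<T\}$ with $0<T<\infty$, and $\{\rho\le T\}$ is compact.
\end{enumerate}

\begin{theorem}\label{ext}
Let $\Omega=\{\rho\le0\}$ have nonempty interior. Suppose that
\begin{enumerate}
\item $\rho$ is strictly plurisubharmonic and has no critical points on $\{0\le\rho\le T\}$;
\item $\omega_0$ has $K<0$ on $\Omega$, and $\partial\Omega$ is strictly convex for $\omega_0$.
\end{enumerate}
Then there is a smooth function $F$ such that $\omega=\omega_0+\ddb F(\rho)$ is a complete K\"ahler metric on $X$ with bounded curvature and $K<0$. It can be chosen equal to $\omega_0$ on any given compact subset of $\{\rho<0\}$. In case \textup{(B)} its curvature is negatively pinched. If $\omega_0$ is very strongly negative on $\Omega$, then $\omega$ is very strongly negative on $X$.
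\end{theorem}

\begin{remark}
A function as in (1) must exist if $\Omega$ is to be totally convex in a complete K\"ahler manifold with $K\le0$. Indeed, the distance from $\Omega$ then has strictly convex level sets, so a sufficiently convex increasing function of it is strictly plurisubharmonic.
\end{remark}

The proof has three parts. Proposition~\ref{formula} computes the curvature of $\omega$. Proposition~\ref{criterion} reduces its negativity to differential inequalities for $F$. Proposition~\ref{profile} solves these inequalities. For the last assertion of the theorem, read $\mathcal D$ below as the space of all Hermitian tensors, and $K<0$ as very strong negativity.

Put $\xi=\partial\rho$ and $L=\partial\overline\partial\rho$. For a constant $y\ge0$ put
\[
\gamma_y=\omega_0+y\,\ddb\rho .
\]
By compactness and \eqref{hess}, there are $\delta_0>0$ and $\sigma,y_0\in(0,1)$ with the following properties. Hypothesis (1) holds on $\{-\delta_0\le\rho\le0\}$. On this layer, for all $0\le y\le y_0$,
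\begin{equation}\label{layer}
\gamma_y\text{ has }K<0,\qquad |S(v,v)|\le\sigma L(v,\bar v)\quad\text{for }v\in\ker\xi,
\end{equation}
where $S=\nabla\partial\rho$ is computed with $\gamma_y$.

We may also assume that, for some $\mu\ge1$,
\begin{equation}\label{mu}
\omega_0\le\mu L\quad\text{on }\ker\xi,\text{ at all points with }\rho\ge-\delta_0 .
\end{equation}
In case (B) this holds by compactness. In case (A), replace $\rho$ by $f(\rho)$, where $f$ is convex, $f(t)=t$ for $t\le1$, and $f'$ grows fast enough.

\subsection{The curvature formula}
Following the momentum construction of Hwang and Singer \cite{HS}, we describe $F$ through its derivative. Put
\begin{equation}\label{pq}
y=F',\qquad q=\frac{y'}y,\qquad p=\frac{q'}q,\qquad P=F''=qy,\qquad u=p+q,
\end{equation}
and assume $y,q,p>0$. Then
\[
F'''=uP,\qquad F''''=(u^2+u')P,\qquad u'=pq+p'.
\]

Fix a point $x$ with $\rho(x)\ge-\delta_0$. We evaluate these functions at $\rho(x)$, and let $\gamma=\gamma_y$ for this \emph{constant} value of $y$. We write $C$ and $O(\cdot)$ for bounds that are uniform for $x$ in a compact set and independent of $F$ and $H$. In case (B) they are uniform up to $\{\rho=T\}$. Unmarked norms of tensors are taken with respect to $L$.

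The metric $\gamma/(1+y)$ is a convex combination of $\omega_0$ and $\ddb\rho$, so it varies in a compact family. Therefore
\begin{equation}\label{gam}
|S|+|\nabla L|\le C,\qquad |Q_\gamma(H)|\le C(1+y)|H|^2,
\end{equation}
where $\nabla$ is the connection of $\gamma$.

Choose an $L$-orthonormal basis $e_1,\dots,e_{n-1}$ of $\ker\xi$ that diagonalizes $\omega_0$, with eigenvalues $\mu_b\in(0,\mu]$. Let $e_0$ be $\gamma$-orthogonal to $\ker\xi$, with $\xi(e_0)=1$. Put
\[
\zeta_b=L(\,\cdot\,,\bar e_b),\qquad \kappa=\gamma(e_0,\bar e_0),\qquad \theta=\frac P{\kappa+P}.
\]
Then $|e_0|\le C$ and $\kappa\le C(1+y)$. Since $yL(e_0,\bar e_b)=-\omega_0(e_0,\bar e_b)$, we get
\begin{equation}\label{small}
|\zeta_b(e_0)|\le\frac C{1+y},\qquad 0\le1-\theta\le\frac{C(1+y)}{qy}.
\end{equation}
Moreover $L=\sum_b\zeta_b\otimes\bar\zeta_b+\ell\,\xi\otimes\bar\xi$, with $C^{-1}\le\ell\le C$.

The components of a Hermitian tensor $H$ in the coframe $(\xi,\zeta_b)$ are
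\[
a=H(\xi,\bar\xi),\qquad v_b=H(\zeta_b,\bar\xi),\qquad h_{bd}=H(\zeta_b,\bar\zeta_d).
\]
Put $v=\sum_bv_be_b$ and $S[h]=\sum S(e_b,e_d)\overline{S(e_{b'},e_{d'})}\,h_{bb'}h_{dd'}$.

\begin{proposition}\label{formula}
At $x$ we have $-Q_\omega(H)=-Q_\gamma(H)+P\,\mathcal E(H)$, where
\begin{equation}\label{E}
\begin{aligned}
\mathcal E(H)={}&(\tr h)^2+|h|^2+2\sum_bB_b\bigl(ah_{bb}+|v_b|^2\bigr)+\bigl((1-\theta)u^2+u'\bigr)a^2\\
&+(1-\theta)\bigl(S[h]+2u\re S(v,v)\bigr)+\mathcal R .
\end{aligned}
\end{equation}
Here $B_b=p+q\mu_b/(y+\mu_b)$, and
\begin{equation}\label{R}
|\mathcal R|\le C\Bigl((|a|+|v|)|H|+ua^2+u\Bigl(1-\theta+\frac1{1+y}\Bigr)|a||v|\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
Write $\omega=\gamma+\ddb G(\rho)$, with $G(t)=F(t)-yt$. At $x$ we have $G'=0$, and the higher derivatives of $G$ are those of $F$. Use $\gamma$-normal coordinates at $x$. Then $\rho_{ik}=S_{ik}$, the derivatives $\rho_{ik\bar j}$ are the components of $\nabla L$, and
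\begin{align*}
g_{i\bar j}&=\gamma_{i\bar j}+P\xi_i\bar\xi_j,\\
\partial_ig_{k\bar j}&=P\bigl(\xi_iL_{k\bar j}+\xi_kL_{i\bar j}+(S_{ik}+u\xi_i\xi_k)\bar\xi_j\bigr).
\end{align*}

Let $\eta^k=H^{k\bar l}\bar\xi_l$. Thus $\xi(\eta)=a$, $\zeta_b(\eta)=v_b$, and $|\eta|\le C(|a|+|v|)$. For symmetric $(2,0)$-tensors put
\[
\langle A,A'\rangle=A_{ik}\overline{A'_{jl}}\,H^{i\bar j}H^{k\bar l}.
\]
For a covector $\zeta$ write $\xi\odot\zeta=\xi\otimes\zeta+\zeta\otimes\xi$. Then
\begin{equation}\label{pair}
\begin{gathered}
\langle A,\xi\otimes\xi\rangle=A(\eta,\eta),\qquad
|\langle A,\xi\odot\zeta\rangle|\le C|A||\zeta||\eta||H|,\\
\langle\xi\odot\zeta_b,\xi\odot\zeta_b\rangle=2\bigl(ah_{bb}+|v_b|^2\bigr).
\end{gathered}
\end{equation}

By \eqref{curv}, $\mathcal E=I-II$. Here $P\cdot I$ is the contraction of $\partial_i\partial_{\bar j}\partial_k\partial_{\bar l}G(\rho)$ with $H^{i\bar j}H^{k\bar l}$, and $P\cdot II$ is the contraction of the quadratic term of \eqref{curv}.

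The chain rule gives
\begin{align*}
I={}&(\tr LH)^2+\tr(LHLH)+\langle S,S\rangle+O(|\eta||H|)\\
&+2u\bigl(a\tr LH+L(\eta,\bar\eta)+\re S(\eta,\eta)\bigr)+(u^2+u')a^2 .
\end{align*}
The error comes from the four terms that contain a third derivative of $\rho$ and one factor $\xi$ or $\bar\xi$. We have
\begin{gather*}
\tr LH=\tr h+\ell a,\qquad \tr(LHLH)=|h|^2+2\ell|v|^2+\ell^2a^2,\\
L(\eta,\bar\eta)=|v|^2+\ell a^2,\qquad \langle S,S\rangle=S[h]+O(|\eta||H|).
\end{gather*}
Hence
\begin{equation}\label{I}
\begin{aligned}
I={}&(\tr h)^2+|h|^2+S[h]+2u\bigl(a\tr h+|v|^2+\re S(\eta,\eta)\bigr)\\
&+(u^2+u')a^2+O(|\eta||H|+ua^2).
\end{aligned}
\end{equation}

The frame $e_0,e_1,\dots,e_{n-1}$ is $\omega$-orthogonal, with squared lengths $\kappa+P$ and $y+\mu_b$. Evaluating $\partial_ig_{k\bar j}$ on $\bar e_b$ in its last index gives $P\,\xi\odot\zeta_b$. Evaluating it on $\bar e_0$ gives $P(W+u\,\xi\otimes\xi)$, where $W=S+\xi\odot L(\,\cdot\,,\bar e_0)$. So by \eqref{pair},
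\[
II=\sum_b\frac{2P}{y+\mu_b}\bigl(ah_{bb}+|v_b|^2\bigr)
+\theta\bigl(\langle W,W\rangle+2u\re W(\eta,\eta)+u^2a^2\bigr).
\]
By \eqref{pair} and \eqref{small},
\begin{align*}
\langle W,W\rangle&=S[h]+O(|\eta||H|),\\
W(\eta,\eta)&=S(\eta,\eta)+2aL(\eta,\bar e_0)=S(\eta,\eta)+O\Bigl(a^2+\frac{|a||v|}{1+y}\Bigr).
\end{align*}
Now subtract $II$ from \eqref{I}, and use $u-P/(y+\mu_b)=B_b$ and $S(\eta,\eta)=S(v,v)+O(|a||\eta|)$.
\end{proof}

\subsection{A criterion for negativity}
The terms of \eqref{E} that contain $S$ have no sign. They carry the factor $1-\theta$, which becomes small once $y$ is bounded below and $q$ is large. While $y$ is small, they are controlled by the convexity in \eqref{layer}. Put
\[
\|H\|^2=|h|^2+p|v|^2+u'a^2 .
\]

\begin{proposition}\label{criterion}
There are constants $\alpha_0\in(0,1)$ and $c,C_0>0$, and a continuous nondecreasing function $\Lambda\ge1$ on $[-\delta_0,T)$, constant in case \textup{(B)}, with the following property. Suppose that at $t=\rho(x)\ge-\delta_0$,
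\begin{enumerate}[label=(\roman*)]
\item $p'\ge0$ and $pq+p'\ge p^2$;
\item $q\le\alpha_0\max\{1,y\}\,p$;
\item $p,q\ge\Lambda(t)$;
\item $y\ge1$ if $t\ge0$.
\end{enumerate}
Then $-Q_\omega(H)\ge cP\|H\|^2$ for all $H\in\mathcal D$ at $x$. If $y\ge y_0$, then also $|Q_\omega(H)|\le C_0P\|H\|^2$ for all $H$.
\end{proposition}

\begin{proof}
By (i), $u'\ge\max\{p^2,pq\}$. Hence
\begin{equation}\label{w}
p|a|\le\|H\|,\qquad |v|\le p^{-1/2}\|H\|,\qquad |H|\le C\|H\|,\qquad u\le2u'/p .
\end{equation}
By (ii) and \eqref{mu},
\begin{equation}\label{B}
0\le B_b-p\le\mu\alpha_0p,\qquad \frac u{1+y}\le2p .
\end{equation}
It follows that the first line of \eqref{E} is at least
\begin{equation}\label{mainterm}
(\tr h+pa)^2+(u'-p^2)a^2+|h|^2+2p|v|^2-\mu\sqrt n\,\alpha_0\|H\|^2 .
\end{equation}
Since $p^2a^2\le2(\tr h+pa)^2+2n|h|^2$, there is $c=c(n,\sigma)\in(0,1)$ such that
\begin{equation}\label{c}
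(\tr h+pa)^2+(u'-p^2)a^2+(1-\sigma^2)|h|^2+2(1-\sigma)p|v|^2\ge4c\|H\|^2 .
\end{equation}
Choose $\alpha_0$ with $(\mu\sqrt n+2)\alpha_0\le c$.

\emph{Case 1: $y\le y_0$.} By (iv), $x$ lies in the layer where \eqref{layer} holds. The symmetric matrix $S(e_b,e_d)$ then has operator norm at most $\sigma$, so $|S[h]|\le\sigma^2|h|^2$. By (ii), $u\le(1+\alpha_0)p$. Therefore
\[
(1-\theta)\bigl|S[h]+2u\re S(v,v)\bigr|\le\sigma^2|h|^2+2\sigma p|v|^2+2\alpha_0\|H\|^2 .
\]
By \eqref{R}, \eqref{w} and \eqref{B}, $|\mathcal R|\le Cp^{-1/2}\|H\|^2$. Combining these bounds with \eqref{mainterm} and \eqref{c} gives
\[
\mathcal E(H)\ge\bigl(3c-Cp^{-1/2}\bigr)\|H\|^2 .
\]
Finally, $-Q_\gamma(H)\ge0$ for $H\in\mathcal D$ by \eqref{layer}.

\emph{Case 2: $y\ge y_0$.} Now \eqref{small} and \eqref{gam} give
\[
1-\theta\le\frac Cq,\qquad (1-\theta)u\le Cp\Bigl(\frac1p+\frac1q\Bigr),\qquad |Q_\gamma(H)|\le\frac CqP\|H\|^2 .
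\]
By \eqref{R}, \eqref{w} and \eqref{B}, the second line of \eqref{E} is $O(p^{-1/2}+q^{-1})\|H\|^2$. So \eqref{mainterm} and \eqref{c} give
\[
-Q_\omega(H)\ge P\bigl(3c-C(p^{-1/2}+q^{-1})\bigr)\|H\|^2 .
\]

In both cases $C$ is bounded on each set $\{-\delta_0\le\rho\le t\}$, and it is bounded on all of $\{\rho\ge-\delta_0\}$ in case (B). Choose $\Lambda$ so large that (iii) implies $C(p^{-1/2}+q^{-1})\le c$. This proves the lower bound.

For the upper bound in Case 2, note that
\[
(1-\theta)u^2\le2C(p^{-1}+q^{-1})\,u'\le2u' .
\]
Together with \eqref{B}, this bounds the first line of \eqref{E} in absolute value by a multiple of $\|H\|^2$ that depends only on $n$ and $\mu$. The remaining terms have already been estimated.
\end{proof}

\subsection{The choice of $F$}
The function $y$ has to start near $0$ and reach $1$ inside a thin layer. We achieve this with a profile that is about to blow up, and then postpone the blow-up.

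\begin{proposition}\label{profile}
Let $0<\delta\le\delta_0$ satisfy $\alpha_0/(2\delta)\ge\Lambda(0)$. For every large $N$ there is a smooth function $y>0$ on $[-\delta,T)$ that satisfies \textup{(i)--(iv)} and
\begin{equation}\label{start}
y(t)=\Bigl(\frac\tau{\tau-t}\Bigr)^{\alpha_0}\quad\text{for }t\le0,\qquad \tau=\frac{\alpha_0}N .
\end{equation}
For $t$ near $T$ it satisfies $q\ge p$ and $p'\le p^2$. In case \textup{(B)} it satisfies $p=q=1/(T-t)$ for $t$ near $T$.
\end{proposition}

\begin{proof}
Put $s=\log y$ and $\alpha=q/p$. From $s'=q$ and $q'=pq$ we obtain
\begin{equation}\label{al}
\frac{d\alpha}{ds}=1-\frac{p'}{p^2}.
\end{equation}
Thus (i) is equivalent to
\begin{equation}\label{adm}
\frac{d\alpha}{ds}\le\min\{1,\alpha\}.
\end{equation}
If in addition $\alpha=\alpha_0$ for $s\le0$, then $\alpha\le\alpha_0e^s$ for $s\ge0$, and (ii) follows.

Conversely, let $\alpha\colon\R\to[\alpha_0,\infty)$ be smooth, equal to $\alpha_0$ for $s\le0$, and satisfy \eqref{adm}. Define
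\begin{equation}\label{def}
q(s)=N\exp\int_0^s\frac{d\nu}{\alpha(\nu)},\qquad t(s)=\int_0^s\frac{d\nu}{q(\nu)},\qquad y=e^s .
\end{equation}
As a function of $t$, this $y$ satisfies $y'/y=q$ and $q'/q=q/\alpha$. So (i), (ii) and (iv) hold. For $t\le0$ we get \eqref{start}, with $p=1/(\tau-t)$ and $q=\alpha_0p$. Once $\tau\le\delta$, condition (iii) holds on $[-\delta,0]$. Since $p$ and $q$ are nondecreasing, we have $p,q\ge N$ for $t\ge0$.

Fix such a function $\alpha^*$ and a number $s_1$ with $\alpha^*\ge1$ and $d\alpha^*/ds=1$ for $s\ge s_1$. To obtain $\alpha^*$, let it increase with slope at most $\alpha_0$ until it exceeds $1$, and then raise the slope to $1$. For $\alpha=\alpha^*$ and $s\ge s_1$, the function $p$ equals a constant $p_*\ge N$ by \eqref{al}, and $q$ is affine in $s$. Hence $t\to\infty$ as $s\to\infty$. Also $t(s_1)\le s_1/N$.

\emph{Case \textup{(A)}.} Choose a smooth, positive, nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,1]$, $|\chi'|\le1$, and $\Lambda\chi$ bounded. A rapidly convergent convex combination of translates of one cutoff function has these properties. Take $N\ge\max\{1,s_1,\sup\Lambda\chi\}$.

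Use \eqref{def} with $\alpha=\alpha^*$ for $t\le1$. For $t\ge1$, put $p=p_*/\chi$, and solve $q'=pq$ and $y'=qy$. There $p'/p^2=|\chi'|/p_*\in[0,1]$. By \eqref{al}, $0\le d\alpha/ds\le1$, so $\alpha\ge1$ and \eqref{adm} persists. Moreover $q\ge p\ge N/\chi\ge\Lambda$ for $t\ge1$. On $[0,1]$ we have $p,q\ge N\ge\Lambda$.

\emph{Case \textup{(B)}.} Let $\varphi$ be a smooth nonincreasing function, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $r\ge s_1$ put
\[
\alpha_r(s)=1+(\alpha^*(s)-1)\,\varphi(s-r).
\]
Each $\alpha_r$ satisfies \eqref{adm} and equals $1$ for large $s$. The number $T_r=\int_0^\infty ds/q$ given by \eqref{def} is finite and continuous in $r$, and it tends to infinity with $r$. Since $T_{s_1}$ is a constant divided by $N$, for large $N$ there is an $r$ with $T_r=T$. Use this $\alpha_r$, and take $N\ge\Lambda$. For large $s$, the function $p=q$ is a constant multiple of $e^s$, and $T-t=\int_s^\infty d\nu/q=1/q$.
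\end{proof}

\begin{proof}[Proof of Theorem~\ref{ext}]
Take $\delta$ as in Proposition~\ref{profile}, so small that $\{\rho\le-\delta\}$ contains the given compact set. Let $\psi$ be a fixed smooth function that vanishes near $(-\infty,-\delta]$ and equals $1$ near $[-\delta/2,\infty)$. Put
\[
F(t)=\psi(t)\int_{-\delta}^ty(\nu)\,d\nu .
\]
By \eqref{start}, $F\to0$ in $C^4([-\delta,-\delta/2])$ as $N\to\infty$. So for large $N$, the form $\omega$ is a K\"ahler metric with $K<0$ on the compact set $\{\rho\le-\delta/2\}$. On $\{\rho\ge-\delta/2\}$ we have $\omega\ge\omega_0$, and $K<0$ by Proposition~\ref{criterion}.

On $\{\rho\ge0\}$ we have
\begin{equation}\label{low}
\omega\ge y\sum_b\zeta_b\otimes\bar\zeta_b+P\,\xi\otimes\bar\xi .
\end{equation}
Hence $\int_0^\rho\sqrt P\,dt$ is a Lipschitz function there. It tends to infinity as $\rho\to T$. Indeed, $P\ge N$ in case (A), and $P$ is a constant multiple of $(T-t)^{-2}$ near $T$ in case (B). So $\omega$ is complete.

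For $\rho$ near $T$ we have $p\le q$ and $u'\le2q^2$. By \eqref{low},
\[
|H|_\omega^2\ge y^2\bigl(|h|^2+2q|v|^2+q^2a^2\bigr)\ge\tfrac12y^2\|H\|^2 .
\]
Proposition~\ref{criterion} then gives $|Q_\omega(H)|\le2C_0(q/y)|H|_\omega^2$. Since $(q/y)'=(p-q)q/y\le0$, the curvature is bounded.

In case (B), near $T$, the two sides of \eqref{low} are uniformly comparable, $p=q$, $u'=2q^2$, and $q/y$ is a positive constant. Thus $|H|_\omega^2\le Cy^2\|H\|^2$, and
\[
-Q_\omega(H)\ge C^{-1}c\,(q/y)\,|H|_\omega^2\qquad(H\in\mathcal D).
\]
The rest of $X$ is relatively compact, so the curvature is negatively pinched.
\end{proof}

\section{Simply Connected Manifolds}

\begin{theorem}[Related to Theorem~\ref{main1}(1) and (3)]\label{suff}
If $X$ has a unicritical exhaustion, then it has a complete K\"ahler metric of bounded, very strongly negative curvature. If $X$ is as in Theorem~\ref{main1}(3), the curvature can also be chosen negatively pinched.
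\end{theorem}

\begin{proof}
Let $\rho$ be the given function. For the first assertion we may assume that $\rho$ is unbounded, after composing it with a convex increasing function. The critical point $o$ of $\rho$ is a nondegenerate minimum, and we normalize $\rho(o)=0$.

Choose coordinates $z$ centered at $o$ with $\rho_{i\bar j}(o)=\delta_{ij}$. Let $\varphi$ be a cutoff function equal to $1$ near $0$, and put
\[
\omega_0=\ddb\bigl(\rho+\lambda\,\varphi(|z|/r)\,|z|^4\bigr).
\]
At $o$ we have
\[
Q_{\omega_0}(H)=Q_{\ddb\rho}(H)-2\lambda\bigl((\tr H)^2+|H|^2\bigr).
\]
Fix $\lambda$ so that this is negative definite. Since $\omega_0-\ddb\rho=O(\lambda r^2)$, the form $\omega_0$ is K\"ahler for small $r$.

The Hessian of $\rho$ at $o$ is positive definite. So for small $\varepsilon>0$, on the set $\{\rho\le\varepsilon\}$, the metric $\omega_0$ is very strongly negative and $\Hess\rho>0$. Apply Theorem~\ref{ext} to $\rho-\varepsilon$, in case (A) for the first assertion and in case (B) for the second.
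\end{proof}

Theorem~\ref{main1} follows from Theorems~\ref{nec} and~\ref{suff}. For the examples we need one observation.

\begin{lemma}\label{bal}
Let $G\subset\C^n$ be a balanced domain and $\rho$ a smooth strictly plurisubharmonic exhaustion of $G$. Then the average $\bar\rho$ of $\rho$ under $z\mapsto e^{\sqrt{-1}\vartheta}z$ is a unicritical exhaustion.
\end{lemma}

\begin{proof}
The average is again a strictly plurisubharmonic exhaustion. On each complex line through $0$ it is a radial, strictly subharmonic function on a disc or on $\C$. So its radial derivative is positive away from $0$. By invariance, $\bar\rho(z)=\bar\rho(0)+\bar\rho_{i\bar j}(0)z^i\bar z^j+O(|z|^3)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(1) A convex domain has a smooth unbounded convex exhaustion, and adding $|z|^2$ makes it unicritical. Balanced pseudoconvex domains are covered by Lemma~\ref{bal}. A product of K\"ahler Cartan--Hadamard manifolds has $\cK_{\le0}$, and so does a bounded symmetric domain.

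For the other parts we use three results of Cieliebak and Eliashberg.
\begin{enumerate}[label=(\alph*)]
\item Suppose that the Weinstein structure of a Stein manifold $X$ is homotopic to one with Morse function $\phi$. Then $\phi$ becomes a strictly plurisubharmonic exhaustion after composition with suitable diffeomorphisms of $X$ and of $\R$ \cite[Theorem~1.1(b)]{CE}.
\item If $Y$ is a contractible Stein manifold, then $Y\times\C$ has a strictly plurisubharmonic Morse exhaustion with exactly one critical point \cite[Chapter~15]{CE}.
\item A compact Stein domain with boundary $S^3$ has a strictly plurisubharmonic Morse function that is constant on the boundary and has exactly one critical point \cite[Chapter~16]{CE}.
\end{enumerate}
Part (2) follows from (a) and Theorem~\ref{main1}(1), and part (3) follows from (b).

In part (4), if $\partial X\cong S^3$, then $X$ has $\cK_{\pin}$ by (c) and Theorem~\ref{main1}(3). Conversely, if $X$ has $\cK_{\le0}$, then $X\cong\R^4$ is simply connected at infinity. So $\partial X$ is connected and simply connected, and $\partial X\cong S^3$ by Perelman's solution of the Poincar\'e conjecture.
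\end{proof}

\section{Vector Bundles in the Negative Case}

To use Theorem~\ref{ext}, we need a negatively curved metric near the zero section, and we need convex tubes around it. The second requirement follows from the first.

\begin{lemma}\label{tube}
Let $Z$ be a compact totally geodesic submanifold of a Riemannian manifold with $K<0$ near $Z$, and let $d$ be the distance from $Z$. If $\rho$ is smooth and $\rho=d^2+O(d^3)$, then $\Hess\rho>0$ wherever $d$ is positive and small.
\end{lemma}

\begin{proof}
Let $\beta\colon[0,1]\to X$ be the normal geodesic from $Z$ to the given point, so that $|\dot\beta|=d$. A tangent vector $V$ at that point is the end value of a Jacobi field $J$ along $\beta$, with $J(0)=V^t$ tangent to $Z$ and $J'(0)=V^n$ normal to $Z$. In a parallel frame,
\[
J(t)=V^t+tV^n+O(d^2|V|),\qquad J'(t)=V^n+O(d^2|V|).
\]
Since $V^t\perp\dot\beta(0)$, the second variation formula gives, for small $d$ and some $c_1>0$,
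\[
\tfrac12\Hess d^2(V,V)=\int_0^1\bigl(|J'|^2-\Rm(J,\dot\beta,\dot\beta,J)\bigr)dt\ge c_1\bigl(|V^n|^2+d^2|V^t|^2\bigr).
\]
In Fermi coordinates, the Christoffel symbols with a normal upper index and two tangential lower indices are $O(d)$, because $Z$ is totally geodesic. Hence
\[
\Hess(\rho-d^2)(V,V)=O\bigl(d|V^n|^2+d^2|V^n||V^t|+d^3|V^t|^2\bigr).
\]
This is $O(d)\bigl(|V^n|^2+d^2|V^t|^2\bigr)$, and the lemma follows.
\end{proof}

We also use the following elementary fact twice:
\begin{equation}\label{fact}
\parbox{0.85\textwidth}{if $f_1,f_2$ are continuous on a compact set, $f_1\le0$, and $f_2<0$ wherever $f_1=0$, then $\lambda f_1+f_2<0$ for all large $\lambda$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main2}(1)]
Suppose that the metric exists. The totally geodesic zero section has $K<0$. Negative sectional curvature implies negative bisectional curvature, so $E$ is Griffiths-negative by \cite[Theorem~1.1(4)]{Wang}.

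Conversely, let $\omega_M$ have $K<0$. Let $\rho=|w|^2$ be the squared norm of a Griffiths-negative metric on $E$, with curvature $R^E$. Then $\rho$ is a plurisubharmonic exhaustion of $\Tot(E)$. Away from the zero section it is strictly plurisubharmonic and has no critical points. As in \cite[Section~5]{Wang}, we add a large multiple of $\rho^2$, and consider
\[
\omega_0=\lambda\,\pi^*\omega_M+\ddb(\rho+\lambda\rho^2),
\]
where $\pi$ is the projection. This is a K\"ahler metric on $\Tot(E)$. The zero section is the fixed set of the isometry $w\mapsto-w$, so it is totally geodesic.

At a point of the zero section, use normal coordinates on $M$ and a normal frame of $E$. Let $H_M$ and $H_E$ be the two diagonal blocks of $H$. Then \eqref{curv} gives
\begin{align*}
Q_{\omega_0}(H)={}&\lambda\bigl(Q_{\omega_M}(H_M)-2(\tr H_E)^2-2|H_E|^2\bigr)\\
&+2R^E_{i\bar j\alpha\bar\beta}\bigl(H^{i\bar j}H^{\alpha\bar\beta}+H^{i\bar\beta}H^{\alpha\bar j}\bigr).
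\end{align*}
Let $0\ne H\in\mathcal D$. Then $H_M$ is also of the form \eqref{dec}. So the coefficient of $\lambda$ is nonpositive, and it vanishes only if $H_M=H_E=0$. In that case the off-diagonal block has rank one, because $H$ has rank at most two. Writing $H^{i\bar\beta}=U^i\overline{W^\beta}$, the second line becomes $2R^E(U,\overline U,W,\overline W)<0$.

By \eqref{fact}, for large $\lambda$ we have $K<0$ along the zero section, and hence near it. Since $\rho=d^2+O(d^3)$, Lemma~\ref{tube} shows that $\{\rho=\varepsilon\}$ is strictly convex for small $\varepsilon>0$. Apply Theorem~\ref{ext} to $\rho-\varepsilon$, in case (A) for $\Tot(E)$ and in case (B) for $\{\rho<1\}$. The metric is unchanged near the zero section.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}(2)]
Give $Z$ a real-analytic structure, and denote its smooth metric by $g$. By \cite{WB}, $Z$ is the fixed set of an antiholomorphic involution $\iota$ of a complex manifold of complex dimension $\dim Z$. Use holomorphic coordinates $z$ that are real on $Z$. A partition of unity and averaging give a smooth $\iota$-invariant function $\rho$ near $Z$ with
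\[
\rho=2g_{ij}(\re z)\,\im z^i\,\im z^j+O(|\im z|^3).
\]
On $Z$ we have $\rho_{i\bar j}=g_{ij}$. So $\omega_\lambda=\ddb(\rho+\lambda\rho^2)$ is K\"ahler near $Z$, induces the metric $g$, and makes $Z$ Lagrangian. Since $\iota$ is an isometry, $Z$ is totally geodesic.

At a point of $Z$, choose the coordinates with $g_{ij}=\delta_{ij}$. The function $\rho^2$ vanishes to fourth order along $Z$, and at this point
\[
(\rho^2)_{i\bar jk\bar l}=2(\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}).
\]
Therefore
\[
Q_{\omega_\lambda}(H)=Q_{\ddb\rho}(H)-2\lambda\bigl((\tr\re H)^2+2|\re H|^2\bigr).
\]
If $0\ne H\in\mathcal D$ and $\re H=0$, then $\im H$ is a real skew matrix of rank two. So $H$ comes from a two-plane tangent to $Z$, and $Q_{\ddb\rho}(H)<0$.

By \eqref{fact}, $\omega_\lambda$ has $K<0$ near $Z$ for large $\lambda$. Fix such a $\lambda$. Since $\rho=2d^2+O(d^3)$, Lemma~\ref{tube} applies to $\rho/2$. For small $\varepsilon>0$, apply case (B) of Theorem~\ref{ext} to $\rho-\varepsilon$ on $X=\{\rho<2\varepsilon\}$. This manifold has the strictly plurisubharmonic exhaustion $-\log(2\varepsilon-\rho)$, so it is Stein. It is diffeomorphic to the normal bundle of $Z$, which is isomorphic to $TZ$.
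\end{proof}

\section{Counterexamples in the Uniformly Negative Case}\label{Cex}

We finish by showing that a bounded unicritical exhaustion does not imply $\cK_{\le-1}$.

\begin{theorem}[Related to Theorem~\ref{main1}(2)]
For every $n\ge2$ there is a bounded domain $G\subset\C^n$ that has a bounded unicritical exhaustion, and hence has $\cK_{<0}$, but does not have $\cK_{\le-1}$.
\end{theorem}

\begin{proof}
There is a bounded balanced pseudoconvex domain $G\subset\C^n$ that has a continuous Minkowski function and is not Kobayashi complete. This is due to Jarnicki and Pflug \cite{JP} for $n\ge3$, and to Edigarian \cite{Edigarian} for $n=2$.

The Minkowski function is a bounded continuous plurisubharmonic exhaustion of $G$. By the theorem of Kerzman and Rosay \cite{KR}, a bounded domain with such a function also has a bounded smooth strictly plurisubharmonic exhaustion. Lemma~\ref{bal} makes it unicritical.

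Suppose that $G$ had a complete K\"ahler metric with $K\le-1$. By the Ahlfors--Schwarz lemma, the Kobayashi metric would dominate a positive multiple of it. Then $G$ would be Kobayashi complete, which is a contradiction.
\end{proof}

\begin{remark}
We do not obtain a characterization of $\cK_{\le-1}$ or of $\cK_{\pin}$. In particular, our method does not decide whether the bidisc has $\cK_{\le-1}$. Theorem~\ref{main1} also turns the question whether every K\"ahler Cartan--Hadamard manifold is a domain in $\C^n$ into a question with no curvature in it: does every manifold with a unicritical exhaustion embed in $\C^n$ as an open set?
\end{remark}

\end{document}
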